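# Cubulations of smooth manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cooper and Thurston showed that every closed orientable 3–manifold can be paved by cubes with three, four or five cubes around each edge. We prove the corresponding statement for all closed smooth manifolds in all dimensions: there is a cubulation in which every face of codimension two has order 3, 4 or 5. The links come from an explicit list which is finite in each dimension. Cubical structures with associahedral links have a classifying space which is stably an infinite loop space, and the dihedral symmetry of the associahedra forces every vector bundle to lift to it.

---

The subject of this paper is the local complexity of cubulated manifolds. In a cubulation of an $n$–manifold, the *order* of an $(n-2)$–face is the number of $n$–cubes containing it. Order 4 is flat, and orders 3 and 5 are the smallest possible amounts of positive and negative curvature. We show that no other orders are needed.

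**Theorem.** *Every closed smooth manifold has a cubulation in which each face of codimension two has order 3, 4 or 5.*

For orientable 3–manifolds this is due to Cooper and Thurston [7], who also arrange that the edges of orders 3 and 5 form disjoint curves. Their proof uses the universality of the Borromean rings and is special to dimension three. As far as we know, it has remained open in every dimension $n\ge4$ whether these three orders suffice. Bounds on edge orders in triangulated 3–manifolds were sharpened by Brady, McCammond and Meier [4], and valence bounds in general dimension are studied in Frick's thesis [9]. The existence of some finite list of local models for smooth $n$–manifolds follows from the theory of fat triangulations [6], but that theory gives bounds which depend on $n$. The bound 5 is best possible (remark 5.4).

The new difficulty above dimension three comes from Pontryagin classes, which cannot be carried by local models that all have mirror symmetry. We carry them with associahedra. Several of our tools are borrowed. Classifying spaces assembled from links appear in Levitt and Rourke [16]. Associahedra represent characteristic classes in Igusa's work on Witten cycles [13]. Cubical approximation of smooth submanifolds of Euclidean space is treated in [3, 10]. The reduction to the normaliser of a maximal torus is that of Becker and Gottlieb [2], and its approximation by finite subgroups is used by Feshbach [8].

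Section 1 describes the links that will occur. Section 2 shows how a cubulation passes to the boundary of a submanifold of codimension zero. In section 3 we construct the classifying space, and in section 4 we lift vector bundles to it. Section 5 completes the proof.

## 1 Basic definitions and examples

A *cubical complex* is a finite complex of unit cubes, glued by isometries of faces, in which each cube is embedded and two cubes meet in a common face or not at all. A *cubulation* of a PL manifold is a cubical complex PL homeomorphic to it. Smooth manifolds are given their Whitehead PL structure. We use [20] for basic PL topology.

For a simplicial complex $L$ with vertex set $V(L)$, put
$$c(L)=\{x\in[0,1)^{V(L)} : \operatorname{supp}x\in L\}.$$
Then $c(L*L')=c(L)\times c(L')$. The open star of an $a$–dimensional face of a cubical complex has the form $(0,1)^a\times c(L)$, and $L$ is the *link* of the face.

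The *subdivision of mesh $1/q$* cuts each $k$–cube into $q^k$ equal cubes. Every link in the subdivision is a join of a link of the original complex with some copies of $S^0$.

### Associahedral spheres

For $m\ge3$ let $A_m$ be the complex whose vertices are the diagonals of a regular $m$–gon and whose simplexes are the sets of pairwise noncrossing diagonals. Thus $A_3$ is the empty sphere, $A_4=S^0$ and $A_5$ is a pentagon. The link of a simplex of $A_m$ is the join of the complexes belonging to the polygons into which its diagonals cut the $m$–gon.

Let $D_m\subset O(2)$ be the symmetry group of the $m$–gon. The next lemma is the usual description of the secondary fan of a polygon [11, chapter 7].

**1.1 Lemma.** *There is a $D_m$–equivariant PL homeomorphism*
$$c(A_m)\times(0,1)\times\mathbb R^2\cong(0,1)^m,$$
*where $D_m$ acts trivially on $(0,1)$, in the standard way on $\mathbb R^2$, and by permuting coordinates on $(0,1)^m$. Moreover $A_m$ is a PL sphere of dimension $m-4$.*

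*Proof.* Reparametrise the coordinates of $c(A_m)$ by $[0,\infty)$ and the open intervals by $\mathbb R$. Identify $\mathbb R\times\mathbb R^2$ with the affine functions on the plane and $\mathbb R^m$ with the functions on the vertices of the polygon. For a diagonal $d$ let $\rho_d$ be the distance from the line through $d$. Send $(x,\ell)$ to the restriction to the vertices of $\ell+\sum x_d\rho_d$.

This function is convex, and affine on each piece of the dissection $\operatorname{supp}x$. It is therefore the convex envelope of its vertex values. Conversely, the convex envelope of any function on the vertices is creased along noncrossing diagonals, and the jumps in its slope determine $x$ and then $\ell$. So the map is a bijection. It is equivariant and linear on each cone. Dividing by the affine functions exhibits $A_m$ as the complex of a complete simplicial fan in $\mathbb R^{m-3}$. ∎

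Let $\mathcal A$ be the class of finite joins of the $A_m$. It is closed under joins and under taking links.

### Corner spheres

Partition the coordinates of $\mathbb R^p$ into nonempty sets $I_1,\dots,I_r$ of sizes $p_1,\dots,p_r$, and consider
$$\bigcup_{k=1}^r\{y : y_i\ge0\text{ for all }i\in I_k\}.\tag{1.2}$$
The boundary of this set is a union of coordinate orthants, and it projects homeomorphically onto a hyperplane along $(1,\dots,1)$. The link of the origin in the boundary is thus a simplicial $(p-2)$–sphere. We call it the *corner sphere* $S(p_1,\dots,p_r)$.

**Definition.** A sphere is *admissible* if it is a join of associahedral spheres and corner spheres. A cubulation is *admissible* if the link of every face is admissible.

There are only finitely many admissible spheres of each dimension.

**1.3 Lemma.** *An admissible circle has 3, 4 or 5 edges.*

*Proof.* It is one of $S^0*S^0$, $A_5$, $S(3)$, $S(1,1,1)$ and $S(1,2)$. The first two have 4 and 5 edges. The next two come from an octant and the complement of an octant, and have 3 edges. Finally, the boundary of $\{x\ge0\}\cup\{y,z\ge0\}$ has three quadrants in the plane $x=0$ and one in each of the other coordinate planes. ∎

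## 2 Cubulating a boundary

This section proves the following result.

**2.1 Proposition.** *Let $Z$ be an $n$–dimensional cubical complex, let $\Omega\subset Z$ be an open subset which is a PL $n$–manifold, and let $R\subset\Omega$ be a compact PL $n$–submanifold. Suppose that all faces whose interiors meet $\Omega$ have admissible links. Then $\partial R$ has an admissible cubulation.*

### Neighbourhoods of subcomplexes

**2.2 Lemma.** *The proposition holds when $R$ is a regular neighbourhood of a subcomplex $W\subset\Omega$.*

*Proof.* Let $d$ be the $\ell^\infty$ distance within a cube. For $x$ in a cube $C$ put
$$\psi(x)=\min\Bigl\{\frac1{n+1},\ \min_F\frac{d(x,F)}{n+1-\dim F}\Bigr\},$$
where $F$ runs over the faces of $C$ lying in $W$. This does not depend on $C$. Indeed, if $x$ lies in a face $C'$ of $C$, then either $F$ misses $C'$ and $d(x,F)=1$, or $d(x,F)=d(x,F\cap C')$.

The function $\psi$ is PL with zero set $W$. So for $\lambda=1/q$ with $q$ a large integer, $B=\{\psi\le\lambda\}$ is a regular neighbourhood of $W$ in $\Omega$. We take $q>2n+2$. In each cube, $B$ is the union of the boxes
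$$N(F)=\{x : d(x,F)\le(n+1-\dim F)\lambda\}.$$
Hence $B$ and $\partial B$ are subcomplexes of the subdivision of mesh $\lambda$. By uniqueness of regular neighbourhoods it suffices to show that $\partial B$ is admissible.

Let $p\in\partial B$ lie in the interior of the face $G$ of $Z$, and let $L$ be the link of $G$. We claim that near $p$ the set $B$ is the product $(B\cap G)\times c(L)$. Let $x$ be close to $p$ and let $x'$ be its projection to $G$. If $x\in N(F)$, then $F$ meets $G$ and $d(x',F\cap G)\le d(x,F)$, so $x'\in N(F\cap G)$. Conversely, if $F\subset G$ and $x'\in N(F)$, then $x\in N(F)$ as soon as $d(x,x')<\lambda$. This proves the claim.

Now work in $G$, and consider the faces $F\subset G\cap W$ with $p\in N(F)$. Since $p$ is not interior to $B$, each satisfies
$$d(p,F)=(n+1-\dim F)\lambda<\tfrac12 .$$
Any two of them, $F$ and $F'$, therefore meet, and $d(p,F\cap F')$ is the larger of $d(p,F)$ and $d(p,F')$. If they were distinct and of equal dimension, $p$ would be interior to $N(F\cap F')$. So these faces have distinct dimensions.

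Let $I(F)$ be the nonempty set of coordinates which realise the distance $d(p,F)$. For $i\in I(F)$, the distance from $p_i$ to $\{0,1\}$ determines $\dim F$. The sets $I(F)$ are therefore disjoint. After translating $p$ to the origin and choosing the signs of the coordinates, $B\cap G$ is locally the product of a set (1.2) with a Euclidean space.

It follows that the link in $\partial B$ of the small face whose interior contains $p$ is the join of a corner sphere, some copies of $S^0$, and $L$. ∎

### Approximation by subcomplexes

To compare a general $R$ with a subcomplex we use three facts from semialgebraic geometry.

* **(S1)** A closed semialgebraic subset of Euclidean space is the zero set of a $C^1$ semialgebraic function. A $C^1$ semialgebraic function on an open set has finitely many critical values [24].
* **(S2)** If $\varphi$ is a continuous semialgebraic function on a compact semialgebraic set $Y$, there are a finite simplicial complex $K$ and a semialgebraic homeomorphism $h\colon|K|\to Y$ with $\varphi h$ affine on each simplex [22, chapter II].
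* **(S3)** Compact polyhedra which are semialgebraically homeomorphic are PL homeomorphic [23].

**2.3 Lemma.** *In the situation of 2.1 there is a subcomplex $W\subset\Omega$ of a subdivision of $Z$, of some mesh $1/q$, whose regular neighbourhood has boundary PL homeomorphic to $\partial R$.*

*Proof.* We first replace $\partial R$ by a level set. Embed $Z$ in Euclidean space by sending its vertices to basis vectors and extending multilinearly over the cubes. By (S1) there is a semialgebraic function $\varphi\ge0$ on $Z$ which is $C^1$ on each closed cube and has zero set $R$.

Apply (S2) on a compact PL manifold neighbourhood of $R$ in $\Omega$. By (S3), $|K|$ is a PL manifold and the subcomplex $h^{-1}R$ is PL homeomorphic to $R$. For small $\delta>0$, the set $\{\varphi h\le\delta\}$ is a regular neighbourhood of $h^{-1}R$, so it is obtained by adding a collar. Thus $H=\{\varphi=\delta\}$ is semialgebraically homeomorphic to $\partial R$.

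Choose $\delta$ to be a regular value of $\varphi$ on every open face, and different from the values of $\varphi$ at the countably many points with rational coordinates. Put $f=\delta-\varphi$.

At a point of $H$ in the interior of a face, $f$ has nonzero derivative along some coordinate $t$ of that face. This coordinate and the derivative $\partial f/\partial t$ extend continuously over the open star of the face. So $H$ is covered by finitely many open semialgebraic sets $U_1,\dots,U_k\subset\Omega$, each of the form (interval) $\times$ (open set), on which $\partial f/\partial t\ge\gamma>0$. Here $t$ is the suitably oriented interval coordinate. Choose relatively compact subsets $U_i'\subset U_i$ of the same form which still cover $H$, and choose $\eta>0$ with $\{|f|\le\eta\}\subset\bigcup U_i'$.

Next we define $W$. Subdivide with small mesh, and let $W$ consist of the small cubes on all of whose vertices $f$ is positive. Define functions $g_0$ and $g_1$, affine on the simplexes of the barycentric subdivision, by their values at the barycentre $\hat F$ of each small cube $F$:
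$$g_0(\hat F)=\min\{f(v) : v\text{ a vertex of }F\},\qquad g_1(\hat F)=f(\hat F).$$
For a fine enough mesh we have $W\subset\Omega$, both functions are within $\eta$ of $f$, and every small cube meeting $U_i'$ lies in $U_i$.

The values $g_0(\hat F)$ are nonzero, and they are positive exactly when $F\subset W$. For small $s>0$ the same is true of $g=(1-s)g_0+sg_1$. Then $\{g=0\}$ is the boundary of a derived neighbourhood of $W$.

We check that $g$ has slope at least $s\gamma$ in the direction $t$ on each $U_i'$. An $n$–simplex meeting $U_i'$ has an edge parallel to $t$, which joins the barycentre of a cube $F$ to the barycentre of one of its two facets transverse to $t$. Along this edge $g_1$ has slope at least $\gamma$. The minimum of $f$ over the vertices of $F$ is attained on the lower of the two facets, so $g_0$ has slope at least zero.

It remains to compare the zero sets of $f$ and $g$. Take a PL partition of unity $\theta_0,\dots,\theta_k$ subordinate to the cover $\{|f|>\eta\},U_1',\dots,U_k'$. Pass from $f$ to $g$ in $T$ rounds, each round adding the functions $\theta_i(g-f)/T$ one after another.

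Every intermediate function is within $\eta$ of $f$. It also differs from a constant convex combination of $f$ and $g$ by a function with Lipschitz constant $O(1/T)$. For large $T$ it therefore has slope at least $s\gamma/2$ in the direction $t$ on every $U_i'$.

Let $u$ and $u'=u+\theta_i(g-f)/T$ be consecutive functions. If $i=0$ they have the same zeros. Otherwise they agree off a fixed compact subset of $U_i'$, and each has at most one zero on each $t$–line of $U_i'$. For large $T$ the slope bound shows that if one has a zero on such a line then so does the other. Sliding along these lines, and using the identity elsewhere, gives a semialgebraic homeomorphism between their zero sets.

Hence $\{g=0\}$ is semialgebraically homeomorphic to $H$, and so to $\partial R$. Now apply (S3). ∎

Subdivision preserves admissibility of links, so lemmas 2.2 and 2.3 prove proposition 2.1.

**2.4 Corollary.** *Let $Z$ and $\Omega$ be as in 2.1, and let $M$ be a closed PL manifold. If $M\times D^l$, with $l\ge1$, embeds in $\Omega$ as a PL submanifold of codimension zero, then $M$ has an admissible cubulation.*

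*Proof.* By 2.1, $M\times S^{l-1}$ has an admissible cubulation. It contains $M\times D^{l-1}$ in codimension zero, so we may repeat the argument until we reach $M\times S^0$. ∎

**Remark.** Taking $Z$ to be a single cube proves the theorem for stably parallelisable manifolds, and in particular for orientable 3–manifolds. In general we need an ambient complex with the correct tangent bundle.

## 3 The category of blocks

A *block* of *depth* $k$ is a space $(0,1)^a\times c(L)$, where $L\in\mathcal A$ has dimension $k-1$. It is PL homeomorphic to $\mathbb R^{a+k}$. An *isomorphism* of blocks is the product of a symmetry of the cube $(0,1)^a$ with a map induced by a simplicial isomorphism.

For $\sigma\in L$, the *star* of $\sigma$ is the open subset on which the coordinates in $\sigma$ are positive. It is the block $(0,1)^{a+|\sigma|}\times c(\operatorname{lk}\sigma)$. A *morphism* of blocks is an isomorphism onto the star of a simplex, possibly the empty one.

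This defines a category $\mathcal C=\coprod\mathcal C_n$, graded by dimension and symmetric monoidal under cartesian product. Each classifying space $B\mathcal C_n$ is connected, since every block receives a morphism from $(0,1)^n$. Let $B\mathcal C_\infty$ be the telescope formed by repeated multiplication by $(0,1)$.

**3.1 Proposition.** *The homology groups of $B\mathcal C_\infty$ are finitely generated and its fundamental group is abelian.*

*Proof.* Filter $\mathcal C_n$ by depth. A non-invertible morphism strictly increases depth. Let $b=(0,1)^{n-k}\times c(L)$. The category of non-invertible morphisms into $b$ is equivalent to the poset of nonempty simplexes of $L$ under reverse inclusion, so its classifying space is $S^{k-1}$. The $k$th stage of $B\mathcal C_n$ is therefore obtained, up to homotopy, by attaching the Borel constructions
$$(D^k,S^{k-1})\times_{\operatorname{Aut}b}E\operatorname{Aut}b,$$
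one for each of the finitely many isomorphism classes of $L$. Here $\operatorname{Aut}b=\Gamma_{n-k}\times\operatorname{Aut}L$, where $\Gamma_a=\mathbb Z_2\wr\Sigma_a$ is the symmetry group of the $a$–cube.

This description is compatible with stabilisation. In the telescope, the $k$th filtration quotient has homology
$$\bigoplus_L H_{*-k}(\Gamma_\infty\times\operatorname{Aut}L;\ \widetilde H_{k-1}(L)),$$
with $\Gamma_\infty$ acting trivially on the coefficients. By the Barratt–Priddy–Quillen–Segal theorem [1, 21], $\Gamma_\infty$ has the homology of a component of $\Omega^\infty\Sigma^\infty(\mathbb{RP}^\infty_+)$, which is finitely generated in each degree. The first assertion follows.

For the second, let $n\ge3$. The depth zero stage is $B\Gamma_n$. The group $\Gamma_n$ is generated by the transpositions $s_i$ of $x_i$ and $x_{i+1}$, for $1\le i<n$, together with the reflection $s_n$ of $x_n$.

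The block of depth one is $c(S^0)\times(0,1)^{n-1}$, which contains $(0,1)^n$ with $x_1$ as cone coordinate. By van Kampen's theorem it contributes one new generator. This is the involution $s_0$ which exchanges the two points of $S^0$, and it commutes with $s_2,\dots,s_n$. Blocks of greater depth contribute no generators, because their spheres are connected.

Now let $L$ be a circle with $j$ edges, where $j=4$ or $5$. Both circles lie in $\mathcal A$. Embed the block of depth one in $c(L)\times(0,1)^{n-2}$ so that $x_1,x_2$ are the coordinates of a square of $c(L)$. Then $s_0$ and $s_1$ extend to reflections of $L$ in adjacent mirrors, so $(s_0s_1)^j=1$ in $\pi_1B\mathcal C_n$. The two values of $j$ give $s_0=s_1$.

It follows that $s_1$ commutes with $s_2$, and $(s_1s_2)^3=1$ then gives $s_1=s_2$. Continuing, $s_0=s_1=\dots=s_{n-1}$. The group is thus generated by the commuting elements $s_0$ and $s_n$. ∎

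### The map to $BPL$

Let $\mathcal D$ be the simplicial category whose objects are PL manifolds PL homeomorphic to some $\mathbb R^n$ and whose morphism spaces consist of open PL embeddings. It is symmetric monoidal under product. By Kuiper and Lashof [15], $B\mathcal D\simeq\coprod BPL_n$, and the product corresponds to Whitney sum of microbundles. There is an evident symmetric monoidal functor $\mathcal C\to\mathcal D$.

Segal's construction [21] turns this functor into a map of connective spectra
$$\mathbf e\longrightarrow\mathbf{pl},\qquad \Omega^\infty\mathbf{pl}\simeq\mathbb Z\times BPL .$$
The homotopy groups of $\mathbf{pl}$ are finitely generated, since those of $PL/O$ are finite [5, 14, 25].

We use the group completion theorem in the following form [17, 19]. For a homotopy commutative topological monoid with components $\mathcal M_0,\mathcal M_1,\dots$ forming the monoid $\mathbb N$, the natural map $\mathbb Z\times\mathcal M_\infty\to\Omega B\mathcal M$ is acyclic.

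**3.2 Corollary.** *The map $\mathbb Z\times B\mathcal C_\infty\to\Omega^\infty\mathbf e$ is a weak equivalence, and the homotopy groups of $\mathbf e$ are finitely generated.*

*Proof.* An acyclic map induces a surjection on fundamental groups with perfect kernel. By 3.1 the kernel is trivial, so the map is a weak equivalence. A connected $H$–space with finitely generated homology groups has finitely generated homotopy groups. ∎

## 4 Lifting vector bundles

A vector bundle $\xi$ over $Y$ has an underlying PL class $[\xi]\in\mathbf{pl}^0(Y)$.

**4.1 Theorem.** *Let $M$ be a closed connected smooth manifold and $\xi$ a vector bundle over $M$. For some $n$ there is a map $M\to B\mathcal C_n$ whose composite to $BPL$ classifies the stable PL bundle underlying $\xi$.*

*Proof.* Let $\mathbf c$ be the cofibre of $\mathbf e\to\mathbf{pl}$. Its homotopy groups are finitely generated. For a vector bundle $\zeta$ write $o(\zeta)$ for the image of $[\zeta]$ in $\mathbf c$–cohomology. By 3.2 and compactness of $M$, it suffices to show that $o(\xi)=0$. We may add a trivial bundle and assume that $\xi$ has rank $2r$.

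*Reduction to the normaliser.* Let $N=O(2)\wr\Sigma_r\subset O(2r)$, and let $Y\to M$ be the bundle associated to $\xi$ with fibre $O(2r)/N$. This fibre has Euler characteristic 1. By Becker and Gottlieb [2], the projection therefore induces an injection in every cohomology theory. The pull-back of $\xi$ to $Y$ is induced from the standard bundle $\zeta$ over $BN$ by a map $\kappa\colon Y\to BN$. So we must show that $\kappa^*o(\zeta)=0$.

Since $Y$ is a closed manifold, replacing $\mathbf c$ by a high Postnikov truncation does not change $\mathbf c^0(Y)$, and we make this replacement. The group $\mathbf c^0(Y)$ is finitely generated, so an element divisible by every positive integer is zero. It is therefore enough to show that, for each $q\ge1$, the class $o(\zeta)$ has zero image in $(\mathbf c/q)^0(BN)$. Here $\mathbf c/q$ is the cofibre of multiplication by $q$. It has finitely many nonzero homotopy groups, all finite.

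*Reduction to finite subgroups.* Put $G_m=D_m\wr\Sigma_r\subset N$. As $m$ runs through $3!,4!,\dots$ these groups may be chosen nested. Call their union $G_\infty$, and give it the discrete topology.

The groups $G_\infty$ and $N$ are extensions of $\mathbb Z_2\wr\Sigma_r$ by $(\mathbb Q/\mathbb Z)^r$ and $(\mathbb R/\mathbb Z)^r$ respectively. Hence the homotopy fibre of $BG_\infty\to BN$ is $K(\mathbb Q^r,1)$, which is acyclic with finite coefficients. By the Serre and Atiyah–Hirzebruch spectral sequences, the map induces an isomorphism in $\mathbf c/q$–cohomology.

The groups $(\mathbf c/q)^{-1}(BG_m)$ are finite, so their $\varprojlim^1$ vanishes. The Milnor sequence now gives
$$(\mathbf c/q)^0(BN)\cong\varprojlim_m\,(\mathbf c/q)^0(BG_m).$$

*The finite subgroups.* Raising lemma 1.1 to the $r$th power gives a $G_m$–equivariant PL homeomorphism
$$\bigl(c(A_m)\times(0,1)\bigr)^r\times\mathbb R^{2r}\cong(0,1)^{mr},$$
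where $\mathbb R^{2r}$ is the representation defining $\zeta$. Both the first factor on the left and the space on the right are blocks on which $G_m$ acts by automorphisms. They define maps $BG_m\to B\mathcal C$, and so classes in $\mathbf e^0(BG_m)$. The restriction of $[\zeta]$ to $BG_m$ is the image of the difference of these two classes. Thus $o(\zeta)$ restricts to zero on every $BG_m$, which completes the proof. ∎

## 5 Cubulations from blocks

A *block manifold* is a PL manifold with an atlas of open subsets of blocks whose transition maps are, locally, restrictions of composites of morphisms and their inverses. We now realise the maps given by theorem 4.1 by block manifolds. The construction is a form of Haefliger's graph of a $\Gamma$–structure.

We need a standard description of the tangent microbundle. Suppose that a PL manifold $X$ has a finite open cover whose nonempty intersections $X_c$ are all PL homeomorphic to Euclidean space. Then $X$ is homotopy equivalent to the classifying space of the poset of indices $c$, and the functor $c\mapsto X_c$ to $\mathcal D$ classifies $TX$. Indeed, over $X_c$ the tangent microbundle is represented by the product $X_c\times X_c$, and inclusions of these open sets act on the fibres by the same inclusions.

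**5.1 Proposition.** *For every closed connected smooth manifold $M$ there are a block manifold $X$ and a map $u\colon M\to X$ such that $u^*TX$ is stably isomorphic to $TM$ as a PL microbundle.*

*Proof.* Let $Q$ be a regular neighbourhood of $M$ in $(0,1)^j$, for large $j$. Theorem 4.1, applied to $TM$, gives a map $Q\simeq M\to B\mathcal C_n$. By simplicial approximation it is homotopic to the map induced by a functor $\Phi\colon P\to\mathcal C_n$, where $P$ is the poset of simplexes of a triangulation of $Q$.

A chain $c$ in $P$ is a simplex of the barycentric subdivision of $Q$. Let $U_c$ be the intersection of its open star with $\operatorname{int}Q$. This set is PL homeomorphic to $\mathbb R^j$. Define
$$X=\coprod_{\sigma\in P}U_\sigma\times\Phi(\sigma)\Big/\sim,$$
where for $\sigma<\tau$ and $w\in U_\sigma\cap U_\tau$ we identify $(w,x)$ with $(w,\Phi(\sigma<\tau)x)$.

For a given $w$, the elements $\sigma$ with $w\in U_\sigma$ form a chain, and the fibre of $X$ over $w$ is the value of $\Phi$ on the largest of them. It follows that each $U_\sigma\times\Phi(\sigma)$ embeds as an open subset of $X$. Two points of the same fibre lie in one of these subsets, so $X$ is Hausdorff. Each subset is open in the block $(0,1)^j\times\Phi(\sigma)$, and so $X$ is a block manifold.

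The nonempty intersections of these subsets are the sets $X_c=U_c\times\Phi(\min c)$, indexed by chains. Thus $X\simeq Q\simeq M$, and $TX$ is classified by the product of two functors. The functor $c\mapsto U_c$ classifies the tangent bundle of $\operatorname{int}Q$, which is trivial. The functor $c\mapsto\Phi(\min c)$ classifies $TM$ stably. ∎

By lemma 1.3, the next result contains the theorem stated in the introduction.

**5.2 Theorem.** *Every closed smooth manifold has an admissible cubulation.*

*Proof.* We may assume that $M$ is connected. Take $u\colon M\to X$ as in 5.1. The product of $X$ with an open cube is again a block manifold, so we are free to increase its dimension. By general position we may therefore take $u$ to be a PL embedding.

After further stabilisation, a PL submanifold has a normal microbundle $\nu$, with $TM\oplus\nu\cong u^*TX$ [12, 18]. In our case $\nu$ is stably trivial, and one more stabilisation makes it trivial. Hence $X$ contains $M\times D^l$ in codimension zero, for some $l\ge1$.

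Morphisms of blocks preserve the grids of mesh $1/q$, so these grids agree on overlaps of charts. Choose a relatively compact open neighbourhood $\Omega$ of $M\times D^l$ in $X$. For large $q$, a Lebesgue number argument shows that each closed grid cube meeting $\overline\Omega$ lies, together with all the cubes adjacent to it, in a single chart. The grid cubes meeting $\overline\Omega$ and their faces then form a cubical complex $Z\supset\Omega$. Faces whose interiors meet $\Omega$ have links in $\mathcal A$, and corollary 2.4 applies. ∎

Barycentric subdivision gives the triangulated form of the result.

**5.3 Corollary.** *Every closed smooth $n$–manifold has a triangulation in which each $(n-2)$–simplex lies in 4, 6, 8 or 10 simplexes of dimension $n$. The link of each vertex is the join of the barycentric subdivisions of the boundary of a cube and of an admissible sphere.*

*Proof.* The second assertion is immediate. An $(n-2)$–simplex is a flag of faces omitting two dimensions. If these are not consecutive, it has 4 completions. If they are $n-1$ and $n$, the number of completions is twice the order of an $(n-2)$–face. In the remaining cases it is 8 for the dimensions $0,1$ and 6 otherwise. ∎

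**5.4 Remark.** The bound 5 cannot be lowered in any dimension $n\ge2$. If all orders are at most 4, the piecewise Euclidean metric has cone angles at most $2\pi$, so it has nonnegative curvature in the sense of Alexandrov. The fundamental group then has polynomial growth.

**5.5 Remark.** Smoothness was used only to know that the stable tangent bundle of $M$ is a vector bundle. We do not know whether orders 3, 4 and 5 suffice for PL manifolds which cannot be smoothed. The proof of 4.1 is also indirect, and it gives no estimate for the number of cubes.
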